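\documentclass[12pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,natbib,parskip}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Sharp Reverse Riesz--Sobolev Inequality\\ for Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(X\) and \(Y\) be independent and uniform on an origin-symmetric
convex body \(K\subset\R^n\). The Riesz--Sobolev inequality shows that
ellipsoids maximize the probability that \(X+Y\in K\), but it does not
identify the minimum. We prove that the minimum is \((3/4)^n\) and that only
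parallelotopes attain it. This follows from a Brunn--Minkowski inequality for
the measure of all translations that make several convex bodies, of at most two
shapes, intersect pairwise. As a consequence, the cube stochastically maximizes
the norm of every linear combination \(aX+bY\), and also the diameter of a
uniform sample of any size. We further obtain a sharp reverse form of Young's
inequality for an even log-concave function.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

When two points \(X\) and \(Y\) are drawn independently and uniformly from the
unit ball \(K\) of an \(n\)-dimensional normed space, the distribution of the
distance between them depends on the norm. A basic summary is
\begin{equation}
  p(K):=\P(X+Y\in K)=\P(\|X-Y\|_K\le1).
  \label{eq:p}
\end{equation}
This is the probability that two neighbors of a vertex in a random geometric
graph are themselves adjacent \citep{Penrose}. Up to the factor \(4/3\), it is
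also the reduced third virial coefficient of parallel hard particles with
exclusion body \(K\). By the rearrangement inequality of \citet{Riesz} and
\citet{Sobolev}, \(p(K)\) is largest for the Euclidean norm, where it decays at
the exponential rate \((\sqrt3/2)^n\). Which norm makes it smallest?

The usual tools are not suited to this question. Symmetrizing \(K\) increases
\(p(K)\), and so moves away from any minimizer. Log-concavity gives a lower
bound, since the density of \(X+Y\) is nonincreasing along rays and is supported
on \(2K\), but the bound is only \(p(K)\ge2^{-n}\). The cube has
\(p(K)=(3/4)^n\), which leaves an exponential gap. We are not aware of an earlier
determination of the minimum, or of its exponential rate.

This paper shows that the cube is the minimizer in every dimension and is unique
up to linear maps. The comparison holds for entire distributions. For any weights
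\(a\) and \(b\), the variable \(\|aX+bY\|_K\) is stochastically largest when
\(K\) is a cube. The same holds for the diameter of any number of independent
uniform points, and that statement extends to bodies with no center of symmetry.

These results come from a single geometric inequality. Given \(m\) convex
bodies, consider the translations that make every two of them meet. For
\(m=2\), the Brunn--Minkowski inequality bounds the measure of these translations
from below in terms of the two volumes. We prove the corresponding sharp bound
for every \(m\), provided that the bodies have at most two shapes. The
probability in \eqref{eq:p} arises from three copies of \(K/2\).

To prove the bound, we merge two bodies of the same shape into one smaller body.
Their two positions are replaced by a weighted midpoint and a difference. For each
midpoint, the set of admissible differences contains a Minkowski combination of an
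auxiliary convex set with its reflection. The auxiliary sets are chosen so that
their volumes integrate exactly, by Fubini's theorem, and the Brunn--Minkowski
inequality then bounds each fiber. No loss occurs for cubes, so the step can be
repeated until two bodies remain.

Our results complement the literature on rearrangement inequalities and their
extremizers \citep{BLL,Burchard,Christ}, which gives upper bounds for the same
integrals. In that direction, \citet{ABV} show that in any high-dimensional unit
ball most pairs of points are at distance at least about \(\sqrt2\).
\citet{Schneider70} studies the related measure of translates with a
\emph{common} point and shows that simplices maximize it. The closest lower
bounds we know are those of \citet{FuLi}, who estimate convolutions of general
convex bodies and log-concave functions. We use their level-set argument to pass
from sets to functions. Applying the Brunn--Minkowski inequality fiber by fiber is
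also an established technique \citep{MeyerPajor,McMullen}. Our contribution is the
choice of fibers and the merging rule that it yields.

Our analysis is also related to the isotropic constant \(L_K\). Let \(p_k(K)\) be
\(|K|\) times the density at zero of a sum of \(k\) independent uniform points of
a symmetric body \(K\). Then \(p_1=p_2=1\) and \(p_3=p\), while the local central
limit theorem gives \(p_k(K)\sim(2\pi k)^{-n/2}L_K^{-n}\) as \(k\to\infty\). The
conjecture that the cube maximizes \(L_K\) among symmetric bodies is therefore the
limiting form of the assertion that the cube minimizes \(p_k\).\footnote{Without
symmetry, the corresponding simplex inequality is the subject of \citet{OpenAI}.
We do not use that result.} We settle the first nontrivial case, \(k=3\). We do
not prove the assertion for \(k\ge4\), and we do not prove the conjecture on
\(L_K\).

Section~\ref{sec:setup} defines the intersection measure and its benchmark.
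Section~\ref{sec:results} gives the results, and Section~\ref{sec:numerical}
compares the bounds numerically. All proofs appear in the appendix.

\emph{Notation.} We write \([m]:=\{1,\dots,m\}\), and \(|A|\) for Lebesgue
measure in the ambient space of \(A\). Sums of sets are Minkowski sums, and
\(A-B:=\{a-b:a\in A,\ b\in B\}\). If \(0\) is interior to \(K\), then
\(\|x\|_K:=\inf\{t>0:x\in tK\}\).

\section{Problem and Setup}
\label{sec:setup}

A convex body is a compact convex subset of \(\R^n\) with nonempty interior. A
homothet of \(K\) is a set \(rK+z\) with \(r>0\) and \(z\in\R^n\). A
parallelotope is an invertible affine image of \([0,1]^n\). We consider lists of
bodies that satisfy the following condition.

\begin{assumption}[Two Shapes]
\label{assm:shapes}
We have \(m\ge2\), and there are convex bodies \(K,K'\subset\R^n\) such that each
of \(K_1,\dots,K_m\) is a homothet of \(K\) or of \(K'\).
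\end{assumption}

Assumption~\ref{assm:shapes} imposes no symmetry or smoothness and does not
restrict the sizes of the bodies. Our applications take \(K'=K\) or \(K'=-K\).

\subsection{The Pairwise Intersection Measure}

The translates \(K_i-x_i\) and \(K_j-x_j\) meet exactly when
\(x_i-x_j\in K_i-K_j\). Only relative positions matter, so we set \(x_m:=0\) and
define
\begin{equation}
  V(K_1,\dots,K_m)
  :=\bigl|\{(x_1,\dots,x_{m-1}):
      x_i-x_j\in K_i-K_j\text{ for all }1\le i<j\le m\}\bigr|.
  \label{eq:V}
\end{equation}
The set in \eqref{eq:V} is a convex body in \(\R^{n(m-1)}\). For two bodies,
\(V(K_1,K_2)=|K_1-K_2|\). If \(K=-K\), then \(V(K/2,K/2,K/2)=p(K)|K|^2\).

\subsection{The Cube Benchmark}

We compare \(V\) with a quantity that depends only on volumes,
\begin{equation}
  S(K_1,\dots,K_m)
  :=\Biggl(\sum_{i\in[m]}\prod_{j\ne i}|K_j|^{1/n}\Biggr)^{\!n}
  =\Biggl(\prod_{i\in[m]}|K_i|\Biggr)
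   \Biggl(\sum_{i\in[m]}|K_i|^{-1/n}\Biggr)^{\!n}.
  \label{eq:S}
\end{equation}
As Appendix~\ref{app:notation} verifies, \(S\) is the value that \(V\) takes when
the bodies are replaced by axis-parallel cubes of the same volumes.

\section{Main Results}
\label{sec:results}

We first bound the intersection measure and determine the equality cases
(Theorem~\ref{thm:main}). We then derive the consequences for random points
(Theorem~\ref{thm:distance}) and log-concave functions
(Theorem~\ref{thm:functional}).

\subsection{The Intersection Inequality}

\begin{theorem}[Pairwise Intersection Inequality]
\label{thm:main}
Suppose Assumption~\ref{assm:shapes} holds.
\begin{enumerate}[(i)]
\item We have \(V(K_1,\dots,K_m)\ge S(K_1,\dots,K_m)\).
\item If \(m\ge3\), equality holds if and only if \(K_1,\dots,K_m\) are homothets
of a single parallelotope.
\end{enumerate}
\end{theorem}

For \(m=2\), part~(i) is the Brunn--Minkowski inequality, in which a body of any
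shape can take part in an equality case. Part~(ii) shows that a third body removes
this freedom. The theorem rests on the following reduction, which places no
restriction on the bodies that are not being merged.

\begin{prop}[Merging Two Homothets]
\label{prop:merge}
Let \(m\ge3\), let \(K,K_3,\dots,K_m\) be convex bodies, and let \(r_1,r_2>0\).
With \(\rho:=r_1r_2/(r_1+r_2)\),
\begin{equation}
  V(r_1K,r_2K,K_3,\dots,K_m)
  \ge(r_1+r_2)^n\,|K|\;V(\rho K,K_3,\dots,K_m).
  \label{eq:merge}
\end{equation}
\end{prop}

The merged size satisfies \(1/\rho=1/r_1+1/r_2\). By the second expression in
\eqref{eq:S}, the relation \eqref{eq:merge} is therefore an identity when \(V\) is
replaced by \(S\). Assumption~\ref{assm:shapes} serves only to guarantee that two
homothetic bodies are available at each stage. We do not know whether
Theorem~\ref{thm:main}(i) holds for three unrelated shapes.

\subsection{Distances between Random Points}

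\begin{theorem}[Extremal Distance Distributions]
\label{thm:distance}
Let \(X_1,X_2,\dots\) be independent and uniform on a convex body
\(K\subset\R^n\).
\begin{enumerate}[(i)]
\item If \(K=-K\), \(a,b>0\), and \(|a-b|<t<a+b\), then
\begin{equation}
  \P(\|aX_1+bX_2\|_K\le t)\ge\left(1-\frac{(a+b-t)^2}{4ab}\right)^{\!n}.
  \label{eq:reverse-riesz}
\end{equation}
In particular, \(p(K)\ge(3/4)^n\).
\item For every \(K\), every \(k\ge2\), and every \(0<\tau<1\),
\begin{equation}
  \P\bigl(X_i-X_j\in\tau(K-K)\text{ for all }i,j\in[k]\bigr)
  \ge\bigl(k\tau^{k-1}-(k-1)\tau^k\bigr)^n.
  \label{eq:diameter}
\end{equation}
\end{enumerate}
In either part, and for any fixed admissible parameters, equality holds if and
only if \(K\) is a parallelotope.
\end{theorem}

Outside the range in part~(i), the probability does not depend on \(K\). It equals
\((t/\max\{a,b\})^n\) for \(0\le t\le|a-b|\) and equals one for \(t\ge a+b\). Thus
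\eqref{eq:reverse-riesz} is a full stochastic ordering. Integrating it with
\(a=b=1\) gives the largest possible mean distance in an \(n\)-dimensional unit
ball,
\[
  \E\|X_1-X_2\|_K\le2-2\int_0^1(1-u^2)^n\,du
  =2-\frac{2^{2n+1}(n!)^2}{(2n+1)!}.
\]

Part~(ii) orders the diameter of the sample in the norm with unit ball \(K-K\).
For symmetric \(K\) and \(\tau=1/2\), it says that \(k\) uniform neighbors of a
point form a clique with probability at least \(\{(k+1)/2^k\}^n\). Hence the
maximum norm minimizes the clustering coefficients of all orders at once.

\subsection{A Functional Form}

\begin{theorem}[Reverse Young Inequality]
\label{thm:functional}
Let \(f:\R^n\to[0,\infty)\) be even and log-concave with \(0<\int f<\infty\). For
every \(m\ge3\), with \(x_m=0\),
\begin{equation}
  \int\prod_{1\le i<j\le m}f(x_i-x_j)\,dx_1\cdots dx_{m-1}
  \ge\left(\frac{m}{2^{m-1}}\right)^{\!n}
     \left(\int f^{m/2}\right)^{\!m-1}.
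  \label{eq:functional}
\end{equation}
Equality holds for the indicator of an origin-symmetric parallelotope.
\end{theorem}

For \(m=3\), this combines with the sharp Young inequality of \citet{Beckner} and
\citet{BrascampLieb} to give
\[
  \left(\frac34\right)^{\!n}
  \le\frac{\iint f(x)f(y)f(x+y)\,dx\,dy}{\|f\|_{3/2}^3}
  \le\left(\frac{\sqrt3}{2}\right)^{\!n}.
\]
Cubes attain the lower bound and Gaussians attain the upper bound, so both
constants are optimal for even log-concave functions.

\section{Numerical Illustration}
\label{sec:numerical}

Table~\ref{tab:range} gives the extreme values of \(p(K)\) in low dimensions. The
maximum is the classical value for the Euclidean ball \(B\), which follows from the
distance distribution in \citet{Hammersley},
\[
  p(B)=\frac32\,
  \frac{\int_0^{\pi/3}\sin^n\phi\,d\phi}{\int_0^{\pi/2}\sin^n\phi\,d\phi}.
\]

\begin{table}[htbp]
\centering
\caption{Bounds on \(\P(X+Y\in K)\) over symmetric convex bodies.}
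\label{tab:range}
\medskip
\begin{tabular}{cccc}
\toprule
\(n\) & Elementary bound \(2^{-n}\) & Minimum (cube) & Maximum (ball)\\
\midrule
1 & 0.5000 & 0.7500 & 0.7500\\
2 & 0.2500 & 0.5625 & 0.5865\\
3 & 0.1250 & 0.4219 & 0.4688\\
4 & 0.0625 & 0.3164 & 0.3798\\
5 & 0.0313 & 0.2373 & 0.3105\\
\bottomrule
\end{tabular}
\end{table}

In dimensions two and three, the choice of norm has little effect. For example,
every norm on \(\R^3\) satisfies \(27/64\le p(K)\le30/64\). The improvement over
the elementary bound is a factor of \((3/2)^n\).

\appendix

\section{Notation and Preliminary Reductions}
\label{app:notation}

We write \(R:=V/S\). A set \(A\) is called centrally symmetric if \(A=2z-A\) for
some \(z\), which need not be the origin.

\paragraph{Standard facts.}
We use three facts, all of which can be found in \citet{Schneider14}. First, the
Brunn--Minkowski inequality states that nonempty compact convex sets
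\(A,B\subset\R^n\) satisfy
\begin{equation}
  |A+B|^{1/n}\ge|A|^{1/n}+|B|^{1/n}.
  \label{eq:BM}
\end{equation}
For convex bodies, equality holds if and only if \(A\) and \(B\) are homothetic. In
particular, if \(\lambda,\mu>0\) and \(\lambda+\mu=1\), then
\begin{equation}
  |\lambda A-\mu A|\ge|A|,
  \label{eq:reflect}
\end{equation}
and when \(|A|>0\) equality forces \(A\) to be centrally symmetric. Second, for
convex bodies \(A\) and \(B\), the map \(q\mapsto A\cap(q+B)\) is continuous in the
Hausdorff metric on the open set where the two interiors meet. Third, a finite
convex function on \(\R^n\) is differentiable almost everywhere, and its
subgradient is unique at each point of differentiability.

\paragraph{Invariance.}
Translating one body translates the set in \eqref{eq:V}, so it leaves \(V\)
unchanged. Fixing \(x_l=0\) in place of \(x_m=0\) amounts to the substitution
\(x_i\mapsto x_i-x_l\). This linear map and its inverse have integer matrices, so
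it preserves volume. Hence \(V\) is symmetric in its arguments. Applying one
invertible linear map \(T\) to every body multiplies both \(V\) and \(S\) by
\(|\det T|^{m-1}\). All of these operations therefore preserve \(R\).

\paragraph{Homothetic parallelotopes.}
Intervals of lengths \(r_1,\dots,r_m\) meet pairwise exactly when the largest left
endpoint belongs to all of them. If that endpoint comes from interval \(i\), the
left endpoint of each other interval \(j\) ranges over a set of length \(r_j\)
relative to it. Ties have measure zero, so in dimension one
\(V=\sum_i\prod_{j\ne i}r_j\). Two axis-parallel cubes meet if and only if all their
coordinate projections do. For \(K_i=r_i[0,1]^n\), we thus have
\(V=(\sum_i\prod_{j\ne i}r_j)^n=S\). By invariance, \(R=1\) for homothets of any
one parallelotope.

\section{Proofs of Proposition~\ref{prop:merge} and Theorem~\ref{thm:main}}

\subsection{Proof of Proposition~\ref{prop:merge}}

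\begin{proof}
Put \(c:=r_1+r_2\), \(\lambda:=r_1/c\), \(\mu:=r_2/c\), and \(M:=cK\). Then
\begin{equation}
  \lambda\mu c=\rho,\qquad
  \rho+\lambda^2c=r_1,\qquad
  \rho+\mu^2c=r_2,\qquad
  \lambda M-\mu M=r_1K-r_2K.
  \label{eq:weights}
\end{equation}
Fix \(x_3,\dots,x_m\), with \(x_m=0\), satisfying the constraints in \eqref{eq:V}
among themselves, and let
\[
  N:=\bigcap_{j=3}^m(x_j+\rho K-K_j).
\]
This compact convex set, which may be empty, consists of the admissible positions
of the merged body \(\rho K\). By \eqref{eq:weights} and the convexity of \(K\),
for every \(j\ge3\),
\[
  N+\lambda^2M\subseteq x_j+r_1K-K_j,
  \qquad
  N+\mu^2M\subseteq x_j+r_2K-K_j.
\]
It follows that every \((x_1,x_2)\) in the set \(H\) of Lemma~\ref{lem:fiber}
satisfies all constraints in \eqref{eq:V} that involve the index \(1\) or \(2\). By
that lemma, the admissible pairs \((x_1,x_2)\) have measure at least
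\begin{equation}
  |H|\ge|M|\,|N|=c^n|K|\,|N|.
  \label{eq:conditional}
\end{equation}
The integral of \(|N|\) over the admissible \(x_3,\dots,x_{m-1}\) equals
\(V(\rho K,K_3,\dots,K_m)\), with no integration needed when \(m=3\). Integrating
\eqref{eq:conditional} proves \eqref{eq:merge}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
\emph{Step 1: Part~(i).}
For \(m=2\), the claim is \eqref{eq:BM} applied to \(K_1\) and \(-K_2\). If
\(m\ge3\), two of the bodies are homothetic. After translating and reordering, we
can merge them as in Proposition~\ref{prop:merge}. The shorter list again satisfies
Assumption~\ref{assm:shapes}. Because \eqref{eq:merge} is an identity for \(S\),
merging does not increase \(R\). Induction on \(m\) gives \(R\ge1\).

\emph{Step 2: Reduction of equality to three bodies.}
Sufficiency in part~(ii) was shown in Appendix~\ref{app:notation}. For necessity,
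suppose that \(m\ge3\) and \(R=1\). By Step~1, every list obtained by merging also
has \(R=1\). Merging never eliminates a shape. After relabeling, we therefore reach
a triple \((r_1K,r_2K,K')\) such that each original body is a homothet of \(K\) or
of \(K'\), and
\[
  R(r_1K,r_2K,K')=R(\rho K,K')=1.
\]
The equality case of \eqref{eq:BM}, applied to the pair, shows that \(-K'\) is a
homothet of \(K\). After translating \(K'\), we have \(K'=-r_3K\) for some
\(r_3>0\).

\emph{Step 3: Part~(ii).}
For this triple, the proof of Proposition~\ref{prop:merge} uses \(M=cK\) and
\(N=(\rho+r_3)K\), and equality must hold in \eqref{eq:conditional}. By
Lemma~\ref{lem:fiber}, the set \(A_w\) defined there is centrally symmetric for
almost every \(w\) with \(|A_w|>0\). Since \(\lambda\mu c=\rho\),
\[
  c^{-1}A_w=K\cap\left(\frac w\rho-\theta K\right),
  \qquad
  \theta:=\frac{\rho+r_3}{\rho}>1.
\]
Lemma~\ref{lem:rigidity} now shows that \(K\) is a parallelotope. In particular,
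\(K'=-r_3K\) is a homothet of \(K\), and so is every original body.
\end{proof}

\subsection{Supporting Lemmas}

\begin{lemma}[The Fiber Inequality]
\label{lem:fiber}
Let \(M,N\subset\R^n\) be compact and convex, and let \(\lambda,\mu>0\) satisfy
\(\lambda+\mu=1\). Define
\begin{align*}
  H&:=\{(x,y):x\in N+\lambda^2M,\ y\in N+\mu^2M,\ x-y\in\lambda M-\mu M\},\\
  A_w&:=\{s\in M:w-\lambda\mu s\in N\},\qquad w\in\R^n.
\end{align*}
Then \(|H|\ge|M|\,|N|\). If equality holds, \(A_w\) is centrally symmetric for
almost every \(w\) with \(|A_w|>0\).
\end{lemma}

\begin{proof}
The linear map \((w,z)\mapsto(w+\lambda z,w-\mu z)\) has determinant of absolute
value \((\lambda+\mu)^n=1\). Thus \(|H|=\int|H_w|\,dw\), where
\[
  H_w:=\{z:(w+\lambda z,\,w-\mu z)\in H\}.
\]
Take \(s,s'\in A_w\) and put \(z:=\lambda s-\mu s'\). Then
\begin{align*}
  w+\lambda z&=(w-\lambda\mu s')+\lambda^2s\in N+\lambda^2M,\\
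  w-\mu z&=(w-\lambda\mu s)+\mu^2s'\in N+\mu^2M,
\end{align*}
and the difference of these two points is \(z\in\lambda M-\mu M\). Hence
\(\lambda A_w-\mu A_w\subseteq H_w\). Each \(A_w\) is compact and convex, so
\eqref{eq:reflect} gives
\begin{equation}
  |H_w|\ge|\lambda A_w-\mu A_w|\ge|A_w|,
  \label{eq:fiberwise}
\end{equation}
which also holds when \(A_w\) is empty. By Fubini's theorem,
\[
  \int|A_w|\,dw=\int_M|N+\lambda\mu s|\,ds=|M|\,|N|.
\]
Integrating \eqref{eq:fiberwise} proves the inequality. If \(|H|=|M|\,|N|\), both
inequalities in \eqref{eq:fiberwise} are equalities for almost every \(w\). The
equality case of \eqref{eq:reflect} gives the last assertion.
\end{proof}

\begin{lemma}[Symmetric Intersections]
\label{lem:rigidity}
Let \(K\) be a convex body and let \(\theta>1\). Suppose \(K\cap(q-\theta K)\) is
centrally symmetric for almost every \(q\) for which it has nonempty interior. Then
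\(K\) is a parallelotope.
\end{lemma}

\begin{proof}
Central symmetry is preserved under Hausdorff limits. By continuity of
intersections, the hypothesis therefore holds for every \(q\) for which the
intersection has nonempty interior. It is also unaffected by translating \(K\).

\emph{Step 1: \(K\) is centrally symmetric.}
Translate \(K\) so that \(z=0\) maximizes \(|K\cap(2z-K)|\). The maximum is
positive, so \(0\) is interior to \(K\). The body \(A:=K\cap(-\theta K)\) contains
\(K\cap(-K)\) and has some center \(z\). Since \(A\subseteq K\cap(2z-K)\), we have
\(|A|\le|K\cap(-K)|\), and hence \(A=K\cap(-K)\). Writing \(\|\cdot\|\) for
\(\|\cdot\|_K\), this says that
\[
  \max\{\|y\|,\ \theta^{-1}\|{-y}\|\}=\max\{\|y\|,\ \|{-y}\|\}
  \qquad\text{for all }y.
\]
The left side would be strictly smaller if \(\|{-y}\|>\|y\|\). Thus
\(\|{-y}\|\le\|y\|\) for all \(y\), so \(K=-K\) and \(\|\cdot\|\) is a norm.

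\emph{Step 2: Cutting \(K\) near one face.}
Let \(U\) be the set of gradients of the norm at its points of differentiability
on \(\partial K\). Fix such a point \(x\), with gradient \(u\). Then
\(\ip ux=1\) and \(|\ip uy|\le\|y\|\) for all \(y\). For \(0\le\delta<1\), define
\[
  B_\delta:=\{y\in K:\|y+(\theta-1+\delta)x\|\le\theta\}.
\]
This is \(K\cap(q-\theta K)\) with \(\|q\|=\theta-1+\delta<1+\theta\). It thus has
nonempty interior, and \(B_\delta=-\eta_\delta-B_\delta\) for some
\(\eta_\delta\in\R^n\). As \(\delta\downarrow0\), we have \(B_\delta\to B_0=K\), so
\(\eta_\delta\to0\). The functional \(\ip u\cdot\) has range \([-1,1-\delta]\) on
\(B_\delta\), with the endpoints attained at \(-x\) and \((1-\delta)x\). Therefore
\(\ip u{\eta_\delta}=\delta\), and \(\eta_\delta\ne0\) for \(\delta>0\). Choose a
sequence \(\delta\downarrow0\) along which
\(\eta_\delta/\|\eta_\delta\|\to e\), where \(\|e\|=1\).

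\emph{Step 3: \(\ip ve=0\) for every \(v\in U\setminus\{u,-u\}\).}
Let \(v\) be the gradient at \(y\in\partial K\). For both choices of sign,
\begin{equation}
  \|{\pm y}+(\theta-1)x\|<\theta.
  \label{eq:strict}
\end{equation}
Indeed, if equality held, a norming functional of \(\pm y+(\theta-1)x\) would take
the value one at both \(\pm y\) and \(x\). Uniqueness of subgradients at these
points would then give \(\pm v=u\).

For small \(\delta\), \eqref{eq:strict} shows that \(y\in B_\delta\). Since
\(y\in\partial K\), it lies in \(\partial B_\delta\), and by symmetry so does
\(-y-\eta_\delta\). At this second point, the constraint
\(\|\cdot+(\theta-1+\delta)x\|\le\theta\) is strict for small \(\delta\), again by
\eqref{eq:strict}. The point must therefore lie in \(\partial K\), which gives
\(\|y+\eta_\delta\|=1=\|y\|\). Differentiability at \(y\) yields
\(\ip v{\eta_\delta}=o(\|\eta_\delta\|)\), and hence \(\ip ve=0\).

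\emph{Step 4: Conclusion.}
The identity \(\|y\|=\sup_{v\in U}\ip vy\) holds wherever the norm is
differentiable, and so everywhere by continuity. Applying it at \(e\) and using
Step~3 shows that \(\ip ue\ne0\). Thus \(u\) is not in the span of
\(U\setminus\{u,-u\}\). Since \(u\in U\) was arbitrary and \(U=-U\), it follows
that \(U=\{\pm u_1,\dots,\pm u_l\}\) for linearly independent
\(u_1,\dots,u_l\). Consequently,
\[
  K=\{y:|\ip{u_i}y|\le1\text{ for all }i\in[l]\}.
\]
Boundedness forces \(l=n\), so \(K\) is a parallelotope.
\end{proof}

\section{Proofs of Theorems~\ref{thm:distance} and~\ref{thm:functional}}

\subsection{Proof of Theorem~\ref{thm:distance}}

\begin{proof}
\emph{Step 1: Part~(i).}
The numbers
\[
  r_1:=\frac{a-b+t}2,\qquad r_2:=\frac{b-a+t}2,\qquad r_3:=\frac{a+b-t}2
\]
are positive and satisfy \(r_1+r_3=a\), \(r_2+r_3=b\), and \(r_1+r_2=t\). Since
\(K=-K\),
\begin{align*}
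  V(r_1K,r_2K,r_3K)
  &=|\{(x,y)\in aK\times bK:x-y\in tK\}|\\
  &=(ab)^n|K|^2\,\P(\|aX_1+bX_2\|_K\le t).
\end{align*}
Also, \(r_1r_2+r_1r_3+r_2r_3=ab-r_3^2\), so
\(S(r_1K,r_2K,r_3K)=(ab-r_3^2)^n|K|^2\). Theorem~\ref{thm:main} gives
\eqref{eq:reverse-riesz} together with its equality case.

\emph{Step 2: Part~(ii).}
Take \(m=k+1\), \(K_1=\dots=K_k=\tau K\), and \(K_m=-(1-\tau)K\). For
\(i,j\in[k]\), we have \(K_i-K_m=K\) and \(K_i-K_j=\tau(K-K)\). Thus \(V\) equals
\(|K|^k\) times the probability in \eqref{eq:diameter}, while
\[
  S=\bigl(\tau^k+k\tau^{k-1}(1-\tau)\bigr)^n|K|^k.
\]
Theorem~\ref{thm:main}(i) proves \eqref{eq:diameter}. These bodies are homothets
of one parallelotope exactly when \(K\) is a parallelotope, so
Theorem~\ref{thm:main}(ii) gives the equality case.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:functional}}

\begin{proof}
We follow the level-set and tensorization argument in the proof of
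\citet[Proposition~2.5]{FuLi}. Let \(J(f)\) denote the left side of
\eqref{eq:functional}, and put \(\kappa:=m2^{1-m}\) and \(\alpha:=m/2\). Both sides
are homogeneous of degree \(\binom m2\) in \(f\), so we may assume
\(f(0)=\max f=1\). For \(t>0\), the set \(E_t:=\{f\ge e^{-t}\}\) agrees, up to a
null set, with an origin-symmetric convex body. Let
\[
  W:=\sup_{t>0}e^{-\alpha t}|E_t|.
\]

\emph{Step 1: \(J(f)\ge\kappa^nW^{m-1}\).}
We have \(f\ge e^{-t}\) on \(E_t\). Applying Theorem~\ref{thm:main} to \(m\) copies
of the closure of \(E_t/2\),
\[
  J(f)\ge e^{-t\binom m2}\kappa^n|E_t|^{m-1}
  =\kappa^n\bigl(e^{-\alpha t}|E_t|\bigr)^{m-1}.
\]
Taking the supremum over \(t\) proves the claim.

\emph{Step 2: \(\int f^\alpha\le(2n+2)W\).}
Put \(T:=2n/\alpha\). For \(t\ge T\), log-concavity and \(f(0)=1\) give
\(E_t\subseteq(t/T)E_T\), so that
\[
  |E_t|\le(t/T)^n|E_T|\le e^{\alpha(t-T)/2}|E_T|.
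\]
The layer-cake formula then yields
\[
  \int f^\alpha=\alpha\int_0^\infty e^{-\alpha t}|E_t|\,dt
  \le\alpha TW+\alpha W\int_T^\infty e^{-\alpha(t-T)/2}\,dt
  =(2n+2)W.
\]

\emph{Step 3: Removing the dimensional factor.}
The function \(f^{\otimes l}\) is even and log-concave on \(\R^{nl}\), and both
\(J\) and the integral of the \(\alpha\)th power are multiplicative under tensor
products. Applying Steps~1 and~2 to it gives
\[
  J(f)^l\ge\frac{\kappa^{nl}}{(2nl+2)^{m-1}}
  \left(\int f^\alpha\right)^{\!l(m-1)}.
\]
Taking \(l\)th roots and letting \(l\to\infty\) proves \eqref{eq:functional}. If
\(f\) is the indicator of an origin-symmetric parallelotope \(P\), then
\(J(f)=V(P/2,\dots,P/2)=\kappa^n|P|^{m-1}\) by Appendix~\ref{app:notation}, so
equality holds.
\end{proof}

\end{document}
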